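\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\vp}{\varphi}
\newcommand{\ZR}{\mathbb R}
\newcommand{\ZT}{\mathbb T}
\newcommand{\ZQ}{\mathbb Q}
\newcommand{\ZE}{\mathbb E}
\newcommand{\co}{\mathcal O}
\newcommand{\ca}{\mathcal A}
\newcommand{\cb}{\mathcal B}
\newcommand{\cc}{\mathcal C}
\newcommand{\cq}{\mathcal Q}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fl}{\mathfrak l}
\newcommand{\SL}{\mathrm{SL}}
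\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Shifted convolution sums in short boxes over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that shifted convolution sums of holomorphic Hilbert cusp forms have power cancellation in every box of volume at least $X^{2/3-\de}$, where $X$ is the size of the norms involved. The bound is uniform in the shape of the box and in the shift, and it goes below the exponent $2/3$ at which the spectral method stops.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the correlation between the Fourier coefficients of Hilbert cusp forms and their translates. We prove that this correlation is small even on regions that are too small for the spectral method, and we record two consequences.

\subsection{Overview}
Consider first the normalized coefficients $\la(n)$ of a cusp form for $\SL_2(\mathbb Z)$. For fixed $h\ne0$, Good \cite{Good} and Jutila \cite{Jutila-I} proved
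\begin{equation}\label{classical}
\sum_{n\le X}\la(n)\overline{\la(n+h)}\ll X^{2/3+\e}.
\end{equation}
This gives cancellation in every interval longer than $X^{2/3+\e}$. The same exponent appears in the additive divisor problem \cite{DI,Motohashi}. It also appears in the hyperbolic circle problem, where it was recently lowered for almost all pairs of centres \cite{CD}.

The exponent has a simple origin. A smooth sum over an interval of length $X/K$ involves about $K^2$ Maass forms. Adding their contributions in absolute value gives $(XK)^{1/2}$, which equals the trivial bound $X/K$ when $K=X^{1/3}$.

Over number fields, the spectral method was developed by Cogdell, Piatetski-Shapiro and Sarnak \cite{Cogdell}, by Blomer and Harcos \cite{BH}, and by Maga \cite{Maga}. Their estimates concern smooth sums over large boxes. For a small box, the same count of forms indicates that the method stops at volume $X^{2/3}$. We know of no published estimate below this threshold.

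Let $F$ be a totally real field of degree $d$, with ring of integers $\co$ and different $\fd$, and put $\co^\vee=\fd^{-1}$. We regard $F$ as a subset of $\ZR^d$. Operations and inequalities between vectors are taken coordinatewise, and
\[
N(x)=\prod_i|x_i|,\qquad e(x)=\exp\Big(2\pi i\sum_ix_i\Big).
\]
A \emph{box} $\cb$ is a product of intervals, and $|\cb|$ is its volume.

\begin{definition}
Let $f$ be a holomorphic cusp form for a congruence subgroup of $\SL_2(F)$, of weight $k=(k_1,\dots,k_d)$ with every $k_i\ge2$ even. Its {\bf normalized coefficients} $\la_f(\nu)$, indexed by totally positive $\nu$, are defined by
\[
f(z)=\sum_{\nu}\la_f(\nu)\prod_i\nu_i^{(k_i-1)/2}\,e(\nu z).
\]
\end{definition}

All cusp forms below are of this kind. For $\SL_2(\co)$ the index $\nu$ runs over $\co^\vee$. The Ramanujan conjecture for these forms, proved by Deligne for $d=1$ and by Blasius \cite{Blasius} in general, gives
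\begin{equation}\label{ram}
\la_f(\nu)\ll_{f,\e}N(\nu)^\e.
\end{equation}
Our main result is the following.

\begin{theorem}\label{main}
For every $d$ there is $\de>0$ with the following property. Let $F$ be totally real of degree $d$, and let $f,g$ be cusp forms for $\SL_2(\co)$. Let $L\in\ZR_{>0}^d$ with $X=N(L)\ge1$, and let $h\in\co^\vee$ be non-zero. If $\cb$ is a box such that $\cb$ and $\cb+h$ are contained in $[L,2L]$, then
\begin{equation}\label{main-est}
\Big|\sum_{\nu\in\cb\cap\co^\vee}\la_f(\nu)\overline{\la_g(\nu+h)}\Big|\le C_{F,f,g}\,X^{-\de}\big(|\cb|+X^{2/3-\de}\big).
\end{equation}
\end{theorem}

Thus there is a power saving whenever $|\cb|\ge X^{2/3-\de}$. The box may be short in one embedding or in all of them, and $h$ may be as large as $L$.

The proof uses no spectral theory. Jutila's circle method \cite{Jutila-circle} and Voronoi summation lead to a weighted $L^2$ expression
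\begin{equation}\label{model}
\sum_q\sum_{y\bmod q}e(-h\bar y/q)\,\big|G(y/q,\sqrt L/q)\big|^2,
\end{equation}
where $G$ is an exponential sum with frequencies $(\mu,\sqrt\mu)$ on a parabola. Sums of this shape go back to Bombieri and Iwaniec \cite{BI}. On a block of $D^2$ neighbouring pairs $(q,y)$, the function $G$ has only about $D$ degrees of freedom. Independent signs could therefore not correlate with $|G|^2$ on such a block; compare Rudelson \cite{Rudelson}. We show that the Kloosterman fractions in \eqref{model} are independent enough for this, by computing the trace of a fourth power. A related use of traces occurs in \cite{GM}. To evaluate the trace we take factorable moduli, as Munshi did in \cite{Munshi}, and apply the $q$-van der Corput method \cite{HB}. Units allow us to treat boxes of all shapes at once.

One expects cancellation as soon as $|\cb|\ge X^\e$, and Theorem \ref{main} is far from that: $\de$ is very small, and we have not optimized it. We do not treat the divisor function, Maass forms, or fields with complex places. We also make no claim about the best exponent for long sums such as \eqref{classical}, which would require in addition a sharp spectral estimate for larger boxes.

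\subsection{Applications}
In both statements $f$ is a cusp form for $\SL_2(\co)$, and $\cb\subset[L,2L]$ is a box with $|\cb|\ge X^{2/3-\de}$. Sums over $\cb$ run over $\co^\vee$.

\subsubsection{The $L^2$ mass of short exponential sums}
Let $\ZT=\ZR^d/\co$ carry its probability measure. A short exponential sum spreads its mass evenly over $\ZT$, up to a power saving.

\begin{corollary}\label{mass}
If $\phi(\al)=\sum_{h\in\co^\vee}c_he(h\al)$ with $\sum|c_h|\le1$, then
\[
\int_\ZT\Big|\sum_{\nu\in\cb}\la_f(\nu)e(\nu\al)\Big|^2\phi(\al)\,d\al=c_0\sum_{\nu\in\cb}|\la_f(\nu)|^2+O(|\cb|X^{-\de}).
\]
\end{corollary}

\subsubsection{Square-root cancellation along translates of a pattern}
The uniformity in $h$ allows arbitrary patterns, whose points may be far apart.

\begin{corollary}\label{pattern}
Let $U\subset\co^\vee$ satisfy $\#U\le X^\de$ and $\cb+U\subset[L,2L]$, and let $|c_u|\le1$. Then
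\[
\sum_{\nu\in\cb}\Big|\sum_{u\in U}c_u\la_f(\nu+u)\Big|^2\ll_\e X^\e|\cb|\,\#U.
\]
\end{corollary}

\medskip
\noindent{\bf Notation:}
Implied constants may depend on $F$, $f$, $g$ and on fixed bump functions. We write $A\sim B$ for $A\ll B\ll A$. Subscripts on vectors are coordinates, and superscripts in parentheses are labels. A vector is dyadic if its coordinates are powers of $2$. The dual of a fractional ideal $\mathfrak a$ under the trace is $\mathfrak a^\vee$. A quantity is negligible if it is $O_A(X^{-A})$ for every $A$. We may assume that $X$ is large.

\section{Proof of Theorem \ref{main}}

\subsection{Preliminary reductions}
The following facts will be used throughout.

\begin{lemma}\label{units}
\begin{enumerate}
\item For every $y\in(\ZR^\times)^d$ there is a unit $u$ such that all coordinates of $|u^2y|$ are $\sim N(y)^{1/d}$.
\item A box of volume $V$ contains $O(1+V)$ points of a fixed fractional ideal. If it is centred at the origin, it contains $O(V)$ non-zero points.
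\item A box of sufficiently large volume contains a fundamental domain for $\ZR^d/\co$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first part follows from Dirichlet's unit theorem. Multiplication by a unit preserves volumes and fractional ideals, so the other two parts reduce to the case of a cube.
\end{proof}

Fix a smooth $W\ge0$ supported in $[-1,1]^d$ with $\int W^2=1$. We will prove a smooth version of Theorem \ref{main} at a single volume.

\begin{proposition}\label{smooth}
Let $\eta>0$ be sufficiently small in terms of $d$. Suppose that $h\ne0$, that $x,x+h\in[L,2L]$, and that $0<H\le L/10$ with $N(H)=X^{2/3-\eta}$. Then
\[
S:=\sum_\nu\la_f(\nu)\overline{\la_g(\nu+h)}\,W\Big(\frac{\nu-x}H\Big)^2\ll N(H)X^{-\eta}.
\]
\end{proposition}

This implies Theorem \ref{main} with $\de=\eta/(5d)$. If $|\cb|\le X^{2/3-\eta/2}$, use \eqref{ram} and Lemma \ref{units}. Otherwise let $H$ be $\rho$ times the vector of side lengths of $\cb$, where $\rho\le X^{-\eta/(2d)}$ is chosen so that $N(H)=X^{2/3-\eta}$. The function
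\[
\nu\mapsto N(H)^{-1}\int_\cb W\big((\nu-x)/H\big)^2dx
\]
takes values in $[0,1]$. It equals ${\bf 1}_\cb$ outside $2d$ boxes of volume $O(\rho|\cb|)$. The sum in \eqref{main-est} is therefore $\ll X^\e\rho|\cb|+X^{-\eta}|\cb|$.

To prove the proposition, put
\[
K=L/H,\qquad \ka=N(K)=X^{1/3+\eta},
\]
and number the embeddings so that $K_1$ is the largest coordinate of $K$. We have $\la_f(u^2\nu)=\la_f(\nu)$ for every unit $u$. So we may multiply $x,h,H,L$ by $u^2$, which does not change $K$. By Lemma \ref{units} we may thus assume
\begin{equation}\label{normal}
H\sim X^{-3\eta/d}K^2,\qquad L\sim X^{-3\eta/d}K^3.
\end{equation}

From now on, $A\lesssim B$ means $A\ll_\eta X^{C\eta}B$, where $C$ depends only on $d$. This absorbs logarithms, the factor in \eqref{ram}, and the powers of $X$ in \eqref{normal}. When a parameter $R\in[1,X]$ is present, $A\lessapprox B$ means $A\lesssim R^CB$. Up to these factors, $H$ is $K^2$, $L$ is $K^3$, and $N(H)$ is $\ka^2$.

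Define
\[
A_f(\al)=\sum_\nu\la_f(\nu)W\Big(\frac{\nu-x}H\Big)e(\nu\al),
\]
and define $A_g$ in the same way with $x+h$ in place of $x$. Then
\begin{equation}\label{circle}
S=\int_\ZT A_f(\al)\overline{A_g(\al)}\,e(h\al)\,d\al.
\end{equation}

\subsection{Voronoi summation and lemmas}
Everything in this subsection about $f$ applies equally to $g$.

Let $\Gamma=\SL_2(\co)$. Two non-zero pairs in $F^2$ that generate the same fractional ideal lie in one $\Gamma$-orbit \cite[Chapter I]{vdG}. Fix a finite set $\Sigma\subset\SL_2(F)$, containing the identity, whose first columns generate integral ideals from every ideal class. For $\si\in\Sigma$, fix a non-zero ideal $\fl\subset\co$ such that $\si^{-1}\Gamma\si$ contains the translations by $\fl$. Fix also a fractional ideal $\fc\supset\co$ containing the entries of all matrices in $\Gamma\si$. For the identity we take $\fl=\fc=\co$. The coefficients of $f|\si$ are supported on $\fl^\vee$.

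\begin{lemma}\label{voronoi}
Let $\left(\begin{smallmatrix}a&b\\q&-y\end{smallmatrix}\right)\in\Gamma\si$ with $q\ne0$, and let $w\in C_c^\infty(\ZR_{>0}^d)$. Put $J(r)=\prod_iJ_{k_i-1}(r_i)$. Then
\[
\sum_\nu\la_f(\nu)e\Big(\frac{\nu a}q\Big)w(\nu)=\frac{c_k}{N(q)}\sum_\mu\la_{f|\si}(\mu)e\Big(\frac{\mu y}q\Big)\int w(t)J\Big(\frac{4\pi\sqrt{\mu t}}{|q|}\Big)dt,
\]
where $|c_k|=(2\pi)^d$.
\end{lemma}
\begin{proof}
Modularity gives
\[
f(a/q+z)=\prod_i(q_iz_i)^{-k_i}\,(f|\si)\big(y/q-1/(q^2z)\big).
\]
This is the stated identity for $w(t)=\prod t_i^{(k_i-1)/2}e(tz)$, because
\[
\int_0^\infty t^{m/2}J_m(2\sqrt{ct})e^{-pt}dt=c^{m/2}p^{-m-1}e^{-c/p}.
\]
The general case follows by Fourier inversion in the real part of $z$.
\end{proof}

For fixed $\si$ and $q$, the class of $y$ modulo $q\fl$ determines $a/q$ modulo $\co$. Indeed, two matrices in $\Gamma\si$ with the same bottom row differ by a translation in $\Gamma$. Summing over $y\in\fc/q\fl$ detects the condition $\mu-\mu'\in q\fc^\vee$. Hence, if $(c_\mu)_{\mu\in\fl^\vee}$ is supported in a box of volume $V$,
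\begin{equation}\label{orth}
\sum_{y\in\fc/q\fl}\Big|\sum_\mu c_\mu e(\mu y/q)\Big|^2\ll(N(q)+V)\sum_\mu|c_\mu|^2.
\end{equation}

We use the standard decomposition
\begin{equation}\label{bessel}
J_m(r)=e^{ir}V(r)+e^{-ir}\overline{V(r)},\qquad r^jV^{(j)}(r)\ll_jr^{-1/2}\quad(r>0).
\end{equation}
Suppose that $|q|\sim Q\ll RK$ and $|\be|\ll RK/(QH)$. Apply Lemma \ref{voronoi} to $A_f(a/q+\be)$. In the variable $t_i$ the phase has derivative $\be_i\pm\sqrt{\mu_i/t_i}/|q_i|$, and the amplitude varies on the scale $H_i$. Repeated integration by parts shows that only $\mu\lesssim R^2K$ contribute. After a smooth dyadic partition in $\mu$ we get, up to a negligible error,
\begin{equation}\label{dual}
A_f(a/q+\be)=\sum_M\int W\Big(\frac{t-x}H\Big)e(\be t)\,\ca_M(t;q,y)\,dt,
\end{equation}
where
\[
\ca_M(t;q,y)=\frac{c_k}{N(q)}\sum_\mu\chi_0\Big(\frac\mu M\Big)\la_{f|\si}(\mu)e\Big(\frac{\mu y}q\Big)J\Big(\frac{4\pi\sqrt{\mu t}}{|q|}\Big).
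\]
Here $\chi_0$ is supported in $[1/2,2]^d$, and $M$ runs over the $\lesssim1$ dyadic vectors with $M\lesssim R^2K$ and $N(M)\gg1$.

Insert \eqref{bessel}, and separate $\mu$ from $q$ in the amplitude by Mellin inversion. For fixed $t$, this writes $\ca_M$ as a superposition, of total mass $\lesssim1$, of functions
\begin{equation}\label{separate}
N(Q)^{-1/2}N(ML)^{-1/4}\,w(q)\,G\big(y/q,u(q)\big).
\end{equation}
In this formula $|w|\le1$, and
\begin{equation}\label{G}
G(z,u)=\sum_{\substack{\mu\in\fl^\vee\\M/2\le\mu\le2M}}b_\mu e(\mu z+\sqrt\mu\,u),\qquad u(q)=\frac{2s\sqrt t}{|q|},
\end{equation}
with $|b_\mu|\le1$ and $s\in\{\pm1\}^d$. Norms of $G(\cdot,u)$ are taken on $\ZR^d/\fl$.

\begin{lemma}\label{L4}
Suppose $M\lessapprox K$. For every box $U$ with sides $K^{1/2}$,
\begin{equation}\label{L4-int}
\int_U\|G(\cdot,u)\|_4^4\,du\lessapprox\ka^{1/2}N(M)^2.
\end{equation}
If also $K\lessapprox Q\lessapprox K$ and $t\sim L$, then
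\begin{equation}\label{L4-sum}
\sum_{q\in\co,\,|q|\sim Q}\ \sum_{y\in\fc/q\fl}\big|G(y/q,u(q))\big|^4\lessapprox\ka^2N(M)^2.
\end{equation}
\end{lemma}
\begin{proof}
Majorize ${\bf 1}_U$ by a non-negative function of integral $O(\ka^{1/2})$ whose Fourier transform is supported in $|\xi|\le K^{-1/2}$. The left side of \eqref{L4-int} is then $O(\ka^{1/2})$ times the number of solutions of
\[
\mu^{(1)}+\mu^{(2)}=\mu^{(3)}+\mu^{(4)},\qquad\Big|\sqrt{\mu^{(1)}}+\sqrt{\mu^{(2)}}-\sqrt{\mu^{(3)}}-\sqrt{\mu^{(4)}}\Big|\le K^{-1/2}.
\]
Put $a=\mu^{(1)}-\mu^{(3)}$ and $b=\mu^{(1)}-\mu^{(4)}$. Then $ab=\mu^{(3)}\mu^{(4)}-\mu^{(1)}\mu^{(2)}$, so the inequality forces
\[
|ab|\ll M^{3/2}K^{-1/2}\lessapprox M.
\]
There are $O(N(M))$ pairs with $ab=0$. Sort the other pairs into $\lesssim1$ classes according to the dyadic size $A$ of $|a|$. By Lemma \ref{units}, a class contains $\lessapprox N(A)N(M/A)=N(M)$ pairs. There are $O(N(M))$ choices of $\mu^{(1)}$, and \eqref{L4-int} follows.

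By \eqref{orth} applied to $G^2$, the inner sum in \eqref{L4-sum} is $\lessapprox\ka\|G(\cdot,u(q))\|_4^4$. In the variable $u$, the function $G$ has frequencies $\lessapprox K^{1/2}$. The points $u(q)$ satisfy $|u(q)|\lessapprox K^{1/2}$, and any box with sides $K^{-1/2}$ contains $\lessapprox1$ of them. So the sum over $q$ is $\lessapprox\ka^{1/2}$ times the integral in $u$ against a rapidly decreasing weight adapted to $|u|\lessapprox K^{1/2}$. Now apply \eqref{L4-int}.
\end{proof}

The next lemma prevents $|A_f|^2$ from concentrating on a small set.

\begin{lemma}\label{arcs}
For $1\le R\le X$ there is a partition $\ZT=\mathfrak M\cup\mathfrak m$, the same for $f$ and $g$, such that
\[
\int_{\mathfrak M}|A_f|^2\lesssim R^{-1}\ka^2,\qquad\int_{\mathfrak m}|A_f|^4\lessapprox\ka^4.
\]
\end{lemma}
\begin{proof}
Given $\al$, Minkowski's theorem provides $(a,q)\in\co^2$ with $q\ne0$, $|q|\ll K$ and $|q\al-a|\ll1/K$. Multiply $(a,q)$ by a suitable element of $F$ with bounded coordinates. We may then assume that it is the first column of a matrix in $\Gamma\si$ for some $\si\in\Sigma$. Thus $\ZT$ is covered by arcs
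\[
\al=a/q+\be,\qquad|q|\sim Q\ll K,\qquad|\be|\ll1/(QK),
\]
with $\lesssim1$ dyadic vectors $Q$. On these arcs \eqref{dual} holds with $M\lesssim K$. Let $\mathfrak M$ be the union of the arcs with $N(Q)\le\ka/R$, and let $\mathfrak m$ be its complement.

Fix $\si$, $q$ and $M$. By Plancherel's theorem in $\be$, their contribution to $\int_{\mathfrak M}|A_f|^2$ is at most a constant times
\[
\sum_{y\in\fc/q\fl}\int W\Big(\frac{t-x}H\Big)^2|\ca_M(t;q,y)|^2dt.
\]
Expand the square. The sum over $y$ forces $\mu-\mu'\in q\fc^\vee$. By \eqref{bessel}, the integral is negligible unless $|\sqrt\mu-\sqrt{\mu'}|\lesssim|q|\sqrt L/H$, and this implies $|\mu-\mu'|\lesssim|q|$. So each $\mu$ has $\lesssim1$ partners $\mu'$, and the display is
\[
\lesssim N(q)\cdot N(q)^{-2}\cdot N(M)\cdot N(H)\frac{N(q)}{N(ML)^{1/2}}\lesssim\ka.
\]
There are $\lesssim\ka/R$ moduli $q$, which proves the first estimate.

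The set $\mathfrak m$ is covered by arcs with $K/R\ll Q\ll K$, each of volume $\lessapprox\ka^{-2}$. For these, \eqref{separate} and \eqref{L4-sum} give
\[
\sum_{q,y}|\ca_M(t;q,y)|^4\lessapprox\ka^{-3}N(M)\lesssim\ka^{-2}.
\]
H\"older's inequality in \eqref{dual} now yields $\int_{\mathfrak m}|A_f|^4\lessapprox\ka^{-2}N(H)^4\ka^{-2}\lesssim\ka^4$.
\end{proof}

The arithmetic input is the following form of the $q$-van der Corput method. Its last step is the Gowers uniformity of Kloosterman fractions, a special case of \cite{FKM}. We derive it from Weil's bound \cite{Weil}: if $\psi$ is a non-trivial additive character of $\mathbb F_p$ and $\Phi$ is a sum of $m\ge1$ partial fractions with distinct simple poles, then $\sum_v\psi(\Phi(v))\ll_m\sqrt p$, the poles being omitted.

\begin{lemma}\label{vdc}
Let $2\le r\le11$, and let $p^{(0)},\dots,p^{(r)}\in\co$ generate distinct prime ideals of degree one with norms in $[P,2P]$. Let $E=E_0\cdots E_r$, where $E_j$ is a function on $\co/p^{(j)}$ bounded by $1$. Suppose that $E_0(y)=\psi(\bar y)$ for $y\ne0$ and $E_0(0)=0$, with $\psi$ a non-trivial additive character. Let $\mathcal T$ be a box centred at the origin whose volume is at least a large multiple of $P^2$. Then there is a random element $t\in\co\cap r\mathcal T$ such that
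\[
|\ZE_t\,E(y+t)|\ll P^{-2^{-12}}\qquad\text{for all }y\in\co.
\]
\end{lemma}
\begin{proof}
For $1\le j\le r$, Lemma \ref{units} shows that $\mathcal T$ contains a fundamental domain for $p^{(j)}p^{(0)}\co$. It therefore contains a set of multiples of $p^{(j)}$ representing each class of $\co/p^{(0)}=\mathbb F_p$ exactly once. Choose $t^{(j)}$ uniformly from this set, independently, and put $t=\sum_jt^{(j)}$.

For $j\ge1$, the factor $E_j(y+t)$ does not depend on $t^{(j)}$. Applying Cauchy--Schwarz once in each variable removes these factors and gives
\[
|\ZE_t\,E(y+t)|^{2^r}\le\ZE_{s\in\mathbb F_p^r}\Big|\ZE_{v\in\mathbb F_p}\,\psi\Big(\sum_{\omega\in\{0,1\}^r}\frac{(-1)^{|\omega|}}{v+\omega\cdot s}\Big)\Big|,
\]
where the poles contribute zero. The $2^r$ poles are distinct for all but a proportion $O(1/p)$ of the vectors $s$. By Weil's bound, the right side is $O(p^{-1/2})$.
\end{proof}

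\subsection{Main argument}

\begin{proof}[Proof of Proposition \ref{smooth}]
Set
\[
c_0=\min\{2^{-12},1/(2d)\},\qquad D=X^{c_0/45},\qquad R=D^{c_1},
\]
where $c_1\in(0,1/d]$ will be chosen small in terms of $d$. Let $Q=RK$ and $P=N(Q)^{1/3}$. Since $P\ge X^{1/9}$, we have
\begin{equation}\label{params}
D^5\le P^{c_0},\qquad D\le K_1,\qquad R^dD\le P^{1/4}.
\end{equation}

\medskip
{\bf Step 1: The circle method.}
Consider the products of three distinct principal prime ideals of degree one that have norms in $[P,2P]$ and do not divide $h\fd$. Since $N(h)\le X$, the last condition excludes $O(1)$ primes. For each such product choose one generator $q$ with $|q|\sim Q$, and let $\cq$ be the set of these generators. By the prime ideal theorem in the principal class,
\[
\Lambda:=\sum_{q\in\cq}\#(\co/q)^\times\gg N(Q)^2(\log X)^{-3}.
\]

Let $\omega\ge0$ be a bump function. Let $\omega_H$ be the periodization of $\omega(H\,\cdot)$, normalized to have integral $1$ on $\ZT$. Define
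\[
I(\al)=\Lambda^{-1}\sum_{q\in\cq}\ \sum_{a\in(\co/q)^\times}\omega_H(\al-a/q).
\]
Two distinct fractions in this sum differ by an element of norm $\gg N(Q)^{-2}$. So a box with sides $\sim1/H$ contains $O(1+N(Q)^2/N(H))$ of them, and $I\lesssim1$.

The Ramanujan sum $\sum_ae(\nu a/q)$ is bounded by the norm of the ideal $(q,\nu\fd)$. For $\nu\ne0$, its sum over $\cq$ is therefore $\ll N(\nu)^\e N(Q)$. As $I$ has mean $1$, Parseval's identity gives
\[
\|1-I\|_2^2\lesssim N(H)/N(Q)^2\lesssim R^{-2d}.
\]

Apply Lemma \ref{arcs} with $R^{c_2}$ in place of $R$. Here $c_2\le1/2$ is so small, in terms of $d$, that the fourth moments on $\mathfrak m$ are $\lesssim R\ka^4$. Using Cauchy--Schwarz on $\mathfrak M$ and H\"older on $\mathfrak m$, we obtain from \eqref{circle}
\begin{equation}\label{jutila}
|S-S'|\lesssim R^{-c_2}\ka^2,\qquad S':=\int_\ZT A_f\overline{A_g}\,e(h\al)I(\al)\,d\al.
\end{equation}

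\medskip
{\bf Step 2: Reduction to a weighted $L^2$ estimate.}
Insert \eqref{dual} and \eqref{separate} in $S'$, with $\si$ the identity, so that $y\equiv-\bar a\pmod q$. Put
\[
\e_q(y)=e(-h\bar y/q)\ \text{ if $y$ is coprime to $q$},\qquad\e_q(y)=0\ \text{ otherwise}.
\]
We have $N(H)^2/\Lambda\lesssim\ka^2$ and $N(Q)^{-1}N(L)^{-1/2}\lesssim\ka^{-5/2}$. Hence
\begin{equation}\label{SZ}
|S'|\lesssim\ka^{-1/2}\sup N(MM')^{-1/4}|Z|,
\end{equation}
where
\[
Z=\sum_{q\in\cq}w(q)\sum_{y\bmod q}\e_q(y)\,G\big(y/q,u(q)\big)\overline{G'\big(y/q,u'(q)\big)}.
\]
The supremum runs over $|w|\le1$ and over data $(G,u)$, $(G',u')$ as in \eqref{G}, with $M,M'\lesssim R^2K$ and $t,t'\sim L$.

H\"older's inequality and \eqref{L4-sum} give $|Z|\lessapprox\ka^2N(MM')^{1/2}$. So if $C_1$ is large in terms of $d$, the terms with $\min\{N(M),N(M')\}\le R^{-C_1}\ka$ contribute $\lesssim R^{-1}\ka^2$ to \eqref{SZ}. In the remaining terms, $K\lessapprox M,M'\lessapprox K$. For these we will prove
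\begin{equation}\label{weighted}
|Z|\lessapprox\ka^3D^{-1/4}.
\end{equation}

\medskip
{\bf Step 3: Localization.}
Tile $\ZR^d$ by boxes with sides $\De=(D,1,\dots,1)$, and keep the tiles $\cc$ that meet $\cq$. There are $\lessapprox\ka/D$ of them, and each contains $O(D)$ moduli. Let $Z_\cc$ be the part of $Z$ with $q\in\cc$.

By \eqref{params}, each tile lies in one orthant and satisfies $|q|\sim Q$. So $u(\cc)$ is a box whose sides are $K^{-1/2}\De$ up to the factors allowed by $\lessapprox$. These boxes have bounded overlap and lie in $|u|\lessapprox K^{1/2}$. Choose $u_\cc\in u(\cc)$ at which $\|G(\cdot,u)\|_4^4$ is at most its mean over $u(\cc)$, and put $\vp_\cc=G(\cdot,u_\cc)$. Then \eqref{L4-int} gives $\sum_\cc\|\vp_\cc\|_4^4\lessapprox\ka^3/D$. Define $\vp'_\cc$ from $G'$ in the same way. By H\"older's inequality,
\begin{equation}\label{sum-tiles}
\sum_\cc\|\vp_\cc\|_4\|\vp'_\cc\|_4\lessapprox\ka^2/D.
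\end{equation}

Fix a tile $\cc$. Let $\chi$ be a bump function on $\ZR_{>0}^d$, bounded by $1$ and equal to $1$ on $[1/2,2]^d$. For $q\in\cq\cap\cc$, define $v_{q,y}\in L^2(\ZT)$ by
\[
v_{q,y}(z)=\sum_\mu\chi(\mu/M)\,e\big(\mu(z-y/q)-\sqrt\mu\,(u(q)-u_\cc)\big).
\]
Then $G(y/q,u(q))=\langle\vp_\cc,v_{q,y}\rangle$. Define $v'_{q,y}$ similarly. We need three properties of these vectors.
\begin{enumerate}
\item By \eqref{orth}, $\sum_{y\bmod q}|\langle\vp,v_{q,y}\rangle|^2\lessapprox\ka\|\vp\|_2^2$ for all $\vp$.
\item For fixed $q,q'$, the inner product $\langle v_{q,y},v_{q',y'}\rangle$ is a smooth function of $y/q-y'/q'\in\ZT$. This function is $\lessapprox\ka$, and its $i$-th partial derivative is $\lessapprox\ka K_i$.
\item The function $v_{q,y}$ is negligible outside a box about $y/q$ with sides $\lessapprox\De/K$.
\end{enumerate}
The third property follows from Poisson summation, since each derivative of $\chi(\mu/M)e(-\sqrt\mu(u(q)-u_\cc))$ in $\mu_i$ costs $\lessapprox\De_i/K_i$.

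Let $\psi\ge0$ be a bump function on $[-1,1]^d$, and let $\psi_z$ be the periodization of $\psi((\cdot-z)K/\De)$. A box with sides $2\De/K$ has volume $O(D/\ka)$, so it injects into $\ZT$. Thus $\psi_z\ll1$, and $\int_\ZT\psi_z(\al)\,dz$ is a constant $\sim D/\ka$. Define operators on $L^2(\ZT)$ by
\[
B_{z,q}\vp=w(q)\sum_{y\bmod q}\e_q(y)\psi_z(y/q)\,\langle\vp,v_{q,y}\rangle\,v'_{q,y},\qquad B_z=\sum_{q\in\cq\cap\cc}B_{z,q}.
\]
Then $Z_\cc$ is a constant $\sim\ka/D$ times $\int_\ZT\langle B_z\vp_\cc,\vp'_\cc\rangle\,dz$.

By property (3), we may restrict $\vp_\cc$ and $\vp_\cc'$ here to $z+U$, where $U$ is a box of volume $\lessapprox D/\ka$. Since
\[
\int_\ZT\|\vp\|_{L^2(z+U)}^4\,dz\ll|U|^2\|\vp\|_4^4,
\]
H\"older's inequality gives, up to a negligible error,
\begin{equation}\label{local}
|Z_\cc|\lessapprox\Big(\int_\ZT\|B_z\|^4dz\Big)^{1/4}\|\vp_\cc\|_4\|\vp'_\cc\|_4.
\end{equation}
In view of \eqref{sum-tiles}, the estimate \eqref{weighted} will follow from
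\begin{equation}\label{fourth}
\int_\ZT\|B_z\|^4dz\lessapprox D^3\ka^4.
\end{equation}

\medskip
{\bf Step 4: The trace.}
We have $\|B_z\|^4\le\tr(B_z^*B_zB_z^*B_z)$. So the left side of \eqref{fourth} is at most the sum, over the $O(D^4)$ quadruples of moduli in $\cq\cap\cc$, of
\[
T=\int_\ZT\tr\big(B_{z,q^{(1)}}^*B_{z,q^{(2)}}B_{z,q^{(3)}}^*B_{z,q^{(4)}}\big)\,dz.
\]
We distinguish two cases.

\smallskip
{\bf Case 1.} Every modulus in the quadruple occurs at least twice. There are $O(D^2)$ such quadruples. Property (1) gives $\|B_{z,q}\|\lessapprox\ka$. The rank of $B_{z,q}$ is at most the number of $y$ with $\psi_z(y/q)\ne0$, which is $\lessapprox D$. Hence $|T|\lessapprox D\ka^4$, and the total contribution is $\lessapprox D^3\ka^4$.

\smallskip
{\bf Case 2.} Some modulus occurs only once. The argument is the same in each position, so suppose that it is $q^{(1)}$. Two distinct moduli in $\cc$ are coprime, because their difference has norm at most $D<P$. So $q^{(1)}$ is coprime to the other three moduli.

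Expand the trace as a sum over $y^{(j)}\bmod q^{(j)}$, and write $x^{(j)}=y^{(j)}/q^{(j)}$. Apart from the factors $w(q^{(j)})$, the summand is the product of
\begin{itemize}
\item the four factors $\e_{q^{(j)}}(y^{(j)})$, two of them conjugated;
\item four inner products as in property (2);
\item the integral $\int_\ZT\prod_j\psi_z(x^{(j)})\,dz$.
\end{itemize}
The last two items depend only on the differences $\xi^{(j)}=x^{(j)}-x^{(1)}$, $j=2,3,4$. Their product is the periodization of a smooth function $\Psi(\xi^{(2)},\xi^{(3)},\xi^{(4)})$, supported in $|\xi^{(j)}|\le2\De/K$, with
\[
|\Psi|\lessapprox D\ka^3,\qquad|\partial\Psi/\partial\xi^{(j)}_i|\lessapprox D\ka^3K_i.
\]

Unfold the periodization, so that $y^{(2)},y^{(3)},y^{(4)}$ run over $\co$. Take $\Theta\in C_c^\infty(\ZR^d)$ whose translates by $\co$ sum to $1$. Write the sum over $y^{(1)}\bmod q^{(1)}$ as a sum over $y\in\co$ with weight $\Theta(y/q^{(1)})$, and put $y^{(j)}=y+m^{(j)}$ with $m^{(1)}=0$. Then
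\[
m^{(j)}=q^{(j)}\xi^{(j)}+(q^{(j)}-q^{(1)})\,y/q^{(1)},
\]
so $|m^{(j)}|\ll R\De$ on the support. There are thus $\lessapprox D^3$ triples $(m^{(2)},m^{(3)},m^{(4)})$.

For a fixed triple, the remaining sum is $\sum_{y\in\co}E(y)\Xi(y)$. Here $E(y)$ is the product of the factors $\e_{q^{(j)}}(y+m^{(j)})$, two of them conjugated, and $\Xi=\Theta\Psi$. The function $\Xi$ is supported in $|y|\ll RK$. Since
\[
|\partial\xi^{(j)}_i/\partial y_i|=\big|1/q^{(j)}_i-1/q^{(1)}_i\big|\ll\De_i/K_i^2,
\]
we have
\begin{equation}\label{Xi}
|\Xi|\lessapprox D\ka^3,\qquad|\partial\Xi/\partial y_i|\lessapprox D\ka^3\De_i/K_i.
\end{equation}

By the Chinese remainder theorem, $E$ is a product of periodic functions, one for each of the at most $12$ primes dividing the four moduli. Let $p^{(0)}$ be a prime factor of $q^{(1)}$. It divides neither the other moduli nor $h\fd$. So its factor has the form $\psi(\bar y)$ with a non-trivial additive character, and Lemma \ref{vdc} applies.

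Let $\mathcal T$ be the box $|t|\le P^{-1/(2d)}K/\De$. By \eqref{params}, its volume is at least $P^{-1/2}\ka/D\ge P^{9/4}$. By \eqref{Xi}, shifting $y$ by an element of $11\mathcal T$ changes $\Xi$ by $\lessapprox P^{-1/(2d)}D\ka^3$. Only $\lessapprox\ka$ points $y$ are involved. With $t$ as in Lemma \ref{vdc}, we conclude that
\begin{align*}
\Big|\sum_yE(y)\Xi(y)\Big|&\lessapprox\sum_y|\Xi(y)|\,|\ZE_t\,E(y+t)|+P^{-1/(2d)}D\ka^4\\
&\lessapprox P^{-c_0}D\ka^4.
\end{align*}
Therefore $|T|\lessapprox P^{-c_0}D^4\ka^4$. The total contribution of this case is $\lessapprox P^{-c_0}D^8\ka^4\le D^3\ka^4$, by \eqref{params}. This proves \eqref{fourth}, and hence \eqref{weighted}.

\medskip
\noindent{\bf Conclusion.}
Combining \eqref{jutila}, \eqref{SZ} and \eqref{weighted}, we obtain
\[
|S|\lesssim\ka^2\big(R^{-c_2}+R^{C_2}D^{-1/4}\big),
\]
where $c_2$ and $C_2$ depend only on $d$. Choose $c_1$ so small that $R^{C_2+1}\le D^{1/4}$. Then
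\[
|S|\ll_\eta X^{C\eta}R^{-c_2}N(H),
\]
where $C$ depends only on $d$, and $R$ is a positive power of $X$ that does not depend on $\eta$. For $\eta$ sufficiently small, this is $\ll N(H)X^{-\eta}$.
\end{proof}

\section{Applications}

\subsection{The $L^2$ mass of short exponential sums}

\begin{proof}[Proof of Corollary \ref{mass}]
By orthogonality, the integral equals
\[
\sum_hc_h\sum_{\nu\in\cb\cap(\cb-h)}\la_f(\nu)\overline{\la_f(\nu+h)}.
\]
The term $h=0$ is the main term. For $h\ne0$, the set $\cb\cap(\cb-h)$ is a box, and both it and its translate by $h$ lie in $[L,2L]$. By Theorem \ref{main}, the inner sum is $O(|\cb|X^{-\de})$, uniformly in $h$.
\end{proof}

\subsection{Square-root cancellation along translates of a pattern}

\begin{proof}[Proof of Corollary \ref{pattern}]
Expand the square. By \eqref{ram}, the diagonal terms contribute $\ll X^\e|\cb|\,\#U$. For $u\ne u'$, apply Theorem \ref{main} to the box $\cb+u$ with $h=u'-u$. These terms contribute $\ll(\#U)^2|\cb|X^{-\de}\le|\cb|\,\#U$.
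\end{proof}

\end{document}
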